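\documentclass[reqno]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\dv}{div}
\newcommand{\R}{\mathbb{R}}
\renewcommand{\epsilon}{\varepsilon}
\numberwithin{equation}{section}

\begin{document}
\title[Time derivative estimates for parabolic $p$-Laplace type equations]{Time derivative estimates for parabolic $p$-Laplace type equations and systems with measurable coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the time derivative of solutions to $u_t-\dv a(x,Du)=f$, where $a$ has $p$-growth with $1<p<\infty$, is merely measurable in $x$, and need not come from a potential. For equations, we prove that bounded local solutions are locally Lipschitz in time whenever $f$ is bounded and H\"older continuous in time. We also prove interior and global $L^q$ estimates for $u_t$ for all $1<q<\infty$, and a weak type $(1,1)$ estimate for measure data. For systems, including the $p$-Laplace system, we obtain the $L^q$ estimates in an explicit range of $q\ge2$. The method extends Br\'ezis's maximal $L^2$ regularity theorem from subdifferentials to all angle-bounded maximal monotone operators.
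\end{abstract}
\maketitle

\section{Introduction}
The subject of this paper is the quasilinear parabolic system
\begin{equation}\label{eq:u}
u_t-\dv a(x,Du)=f
\end{equation}
in $\Omega_T=\Omega\times(0,T)$, where $\Omega\subset\R^n$ is a bounded open set and $u$ takes values in $\R^N$. We speak of an equation when $N=1$. The field $a:\Omega\times\R^{N\times n}\to\R^{N\times n}$ is measurable in $x$, continuous in $\xi$, and $C^1$ in $\xi\ne0$. For some $p\in(1,\infty)$, $s\ge0$, and $0<\nu\le L$, we require
\begin{gather}
a(x,0)=0,\qquad |a(x,\xi)|+(s^2+|\xi|^2)^{1/2}|D_\xi a(x,\xi)|\le L(s^2+|\xi|^2)^{(p-1)/2},\label{growth}\\
\langle D_\xi a(x,\xi)\eta,\eta\rangle\ge\nu(s^2+|\xi|^2)^{(p-2)/2}|\eta|^2,\label{elliptic}
\end{gather}
where $|D_\xi a|$ is the operator norm. These conditions are in force throughout. We assume neither continuity in $x$ nor symmetry of $D_\xi a$. A weak solution is a function $u\in C([0,T];L^2(\Omega))\cap L^p(0,T;W^{1,p}(\Omega))$ satisfying \eqref{eq:u} in the sense of distributions.

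For systems, we fix $\kappa\in(0,1]$ such that
\begin{equation}\label{angle}
\langle D_\xi a(x,\xi)\eta,\eta\rangle\ge\kappa\,|D_\xi a(x,\xi)\eta|\,|\eta|.
\end{equation}
One can always take $\kappa=\nu/L$. We call an exponent $q$ \emph{admissible} if
\begin{equation}\label{admissible}
N=1\ \text{ and }\ 1<q<\infty,\qquad\text{or}\qquad N\ge2,\quad q\ge2,\ \text{ and }\ 1-\frac2q<\kappa .
\end{equation}
For the $p$-Laplace system, with or without a measurable scalar coefficient, Kantorovich's inequality gives $\kappa=2\sqrt{p-1}/p$. The range then becomes
$$
q\ge 2,\qquad \Big(1-\frac2p\Big)^2+\Big(1-\frac2q\Big)^2<1 .
$$
It contains $[2,34]$ when $3/2\le p\le3$.

\subsection{Interior estimates for the time derivative}
Gradient estimates for \eqref{eq:u} have usually been obtained by rebuilding the elliptic theory on intrinsic cylinders. In this way Kuusi and Mingione \cite{KM} proved Riesz potential bounds for $2-\frac1{n+1}<p\le2$, and Dong and Zhu \cite{DZ2} reached $p>\frac{2n}{n+1}$ when $n\ge2$. See \cite{ABDM} for recent Calder\'on--Zygmund estimates of $Du$ in terms of $f$. The elliptic theory goes further: it covers every $p>1$ \cite{DZ1}, and it controls the derivatives of $a(Du)$ \cite{DKM}. If $u_t$ is as integrable as $f$, these elliptic results apply directly on time slices. We therefore ask for estimates of $u_t$.

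Formally, $u_t$ solves a linear equation whose coefficients have size $|Du|^{p-2}$. When $p=2$, $N=1$, and $f=0$, it is bounded by the De Giorgi--Nash theorem. When $p\ne2$, no doubling property or Sobolev inequality is available for this weight. For the $p$-Laplace equation itself, Sobolev regularity in time was studied by Lindqvist \cite{Lindqvist}, and Lee, Lian, Yun, and Zhang \cite{LLYZ} bounded $u_t$ by Bernstein's method. Both arguments differentiate the equation in $x$. For boundary value problems with time independent data, Lipschitz bounds in time follow from homogeneity and comparison; see \cite{BC,HLZ1,HLZ2}. For local solutions with measurable coefficients, the classical theory \cite{DiB} gives H\"older continuity with a small exponent. We show that the exponent in time is $1$.

\begin{theorem}[Lipschitz continuity in time]\label{thm:lip}
Let $N=1$ and $1<p<\infty$, and let $u$ be a weak solution to \eqref{eq:u}. Suppose that, for some $M>0$ and $\alpha\in(0,1]$,
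$$
|u|\le M,\qquad |f|\le M,\qquad |f(x,t)-f(x,t')|\le M|t-t'|^\alpha\quad\text{in }\Omega_T.
$$
Then $u_t$ and $\dv a(x,Du)$ belong to $L^\infty_{\rm loc}(\Omega_T)$. The bound on a compact set depends only on $n$, $p$, $\nu$, $L$, $s$, $M$, $\alpha$, and the distance from the set to $\partial\Omega_T$.
\end{theorem}

Thus the time slices of $u$ solve elliptic equations with locally uniformly bounded right-hand sides. Continuity of $f$ would not suffice, even for the heat equation; see also \cite{LZ}. For rougher $f$ we have the next result, in which $Q_r=B_r\times(-r^2,0)$.

\begin{theorem}[Interior maximal regularity]\label{thm:int}
Let $q$ be admissible, and let $u$ be a weak solution to \eqref{eq:u} in $Q_2$ with $f\in L^q(Q_2)$. Assume one of the following:
\begin{itemize}
\item[(i)] $1<p\le2$ and $\|u\|_{L^q(Q_2)}\le M$;
\item[(ii)] $p>2$, $\|u\|_{L^\infty(Q_2)}\le M$, and, if $N\ge2$, $a(x,\xi)$ is a scalar multiple of $\xi$.
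\end{itemize}
Then
$$
\|u_t\|_{L^q(Q_1)}+\|\dv a(x,Du)\|_{L^q(Q_1)}\le c\,\|f\|_{L^q(Q_2)}+C,
$$
where $c=c(p,q,L/\nu,\kappa)$ and $C$ depends also on $n$, $\nu$, $L$, $s$, and $M$.
\end{theorem}

The assumption $u\in L^q$ cannot be dropped. For $p<\frac{2n}{n+2}$, a suitable multiple of $(-t)^{1/(2-p)}|x|^{-p/(2-p)}$ is a weak solution with $f=0$, and its time derivative is not in $L^q(Q_1)$ for $q\ge n(2-p)/p$.

We give two instances of the passage from elliptic to parabolic estimates.

\begin{corollary}[Gradient estimates via time slices]\label{cor}
Let $N=1$ and $n\ge2$, and let $u$ be a bounded weak solution to \eqref{eq:u} with $f\in L^q(\Omega_T)$.
\begin{itemize}
\item[(i)] There is $\sigma_0=\sigma_0(n,p,\nu,L)>0$ such that, if $a=a(\xi)$ and $1<q<2+\sigma_0$, then $u_t$ and $D[a(Du)]$ belong to $L^q_{\rm loc}(\Omega_T)$.
\item[(ii)] Let $1<p<2$ and $n<q<\infty$. Suppose that
$$|a(x,\xi)-a(x_0,\xi)|\le L\,\omega(|x-x_0|)(s^2+|\xi|^2)^{(p-1)/2}$$
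for a concave modulus $\omega$ with $\int_0^1\omega(\rho)\,d\rho/\rho<\infty$. Then $|Du|^{p-1}$ belongs to $L^q_{\rm loc}(0,T;L^\infty_{\rm loc}(\Omega))$.
\end{itemize}
\end{corollary}

\subsection{Global estimates and measure data}
The interior results rest on an estimate for the problem
\begin{equation}\label{CD}
u_t-\dv a(x,Du)=f\ \text{ in }\Omega_T,\qquad u\in L^p(0,T;W^{1,p}_0(\Omega)),\qquad u(\cdot,0)=0 .
\end{equation}
For linear operators, the maximal regularity theorems of de Simon \cite{dS} and Lamberton \cite{Lamberton} require no symmetry. The classical nonlinear theorem is due to Br\'ezis \cite[Th\'eor\`eme 3.6]{Brezis}; see \cite{AH,CM} for later developments. It gives $\|u_t\|_{L^2}\le\|f\|_{L^2}$ when $a$ is the gradient of a convex potential, because $\langle a(x,Du),Du_t\rangle$ is then an exact derivative. Our estimate needs no potential and, for $q\ge2$, no comparison principle. Without a potential it appears to be new even for $q=2$ when $p\neq2$.

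\begin{theorem}[Maximal regularity without variational structure]\label{thm:glob}
Let $1<p<\infty$, let $q$ be admissible, and let $f\in L^2(\Omega_T)\cap L^q(\Omega_T)$. Then the weak solution to \eqref{CD} satisfies
\begin{equation}\label{MR}
\|u_t\|_{L^q(\Omega_T)}+\|\dv a(x,Du)\|_{L^q(\Omega_T)}\le c\,\|f\|_{L^q(\Omega_T)},
\end{equation}
where $c=c(p,q,L/\nu,\kappa)$ is independent of $n$, $N$, $s$, $\Omega$, and $T$.
\end{theorem}

Let $\mu$ be a finite signed Radon measure on $\Omega_T$. We call $u$ a SOLA to \eqref{CD} with datum $\mu$ if it is the a.e.\ limit of weak solutions with data $f_k\in L^2(\Omega_T)$, where $f_k\rightharpoonup\mu$ as measures and $\limsup_k\|f_k\|_{L^1}\le|\mu|(\Omega_T)$.

\begin{theorem}[Weak type estimate for measure data]\label{thm:meas}
Let $N=1$ and $1<p<\infty$, and let $u$ be a SOLA to \eqref{CD} with datum $\mu$. Then $u$ has an approximate partial derivative $\partial^{\rm ap}_tu$ almost everywhere, and
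$$
\lambda\,\big|\{|\partial_t^{\rm ap}u|>\lambda\}\big|\le c(p,L/\nu)\,|\mu|(\Omega_T)\qquad\text{for all }\lambda>0 .
$$
\end{theorem}

The case $q=2$ has an abstract form. Following \cite{BB} (see also \cite{BH}), a monotone operator $A$ on a real Hilbert space $H$ is called $\gamma$-angle-bounded if
\begin{equation}\label{ab}
\langle y_2^*-y_1^*,y_1-y_0\rangle\le\gamma\,\langle y_2^*-y_0^*,y_2-y_0\rangle\qquad\text{whenever } y_i^*\in Ay_i .
\end{equation}
Subdifferentials satisfy \eqref{ab} with $\gamma=1$.

\begin{theorem}[Angle-bounded operators]\label{thm:abs}
Let $A$ be maximal monotone and $\gamma$-angle-bounded, with $0\in A0$. For every $f\in L^2(0,T;H)$, the problem $u'+Au\ni f$, $u(0)=0$, has a strong solution, and
$$\|u'\|_{L^2(0,T;H)}\le c\,(1+\gamma)\|f\|_{L^2(0,T;H)}$$
with an absolute constant $c$.
\end{theorem}

Unlike \cite{KM,DZ2}, we do not let $a$ depend on $t$. The estimates fail for time dependent coefficients, even H\"older continuous ones (Remark \ref{rem:time}). For general systems, the upper bound in \eqref{admissible} is optimal for dimension-free estimates, up to the endpoint (Remark \ref{rem:sharp}). We do not know whether it is optimal for the $p$-Laplace system, and we do not treat systems with $q<2$.

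Our main device is to regard the difference quotient $z_\sigma=(u(\cdot,t+\sigma)-u(\cdot,t))/\sigma$ as evolving both in the time $t$ and in the step $\sigma$. The evolution in $t$ gives a dissipation term. The evolution in $\sigma$ involves $u$ at three times and has no sign, but it is controlled by the dissipation at steps not exceeding $\sigma$ (Lemma \ref{lem:three}). Integration in $\sigma$ then bounds $z_{0+}=u_t$. For $p=q=2$, the total dissipation measures half a time derivative of $Du$, as in the hidden coercivity of linear equations \cite{Kaplan,AE}; compare also \cite{FS}.

For $q<2$ we adapt the obstacle decomposition of Ouyang, Spector, and Stockdale \cite{OSS} and De Filippis, Kuusi, and Mingione \cite{DKM}, with a testing argument from \cite{BS}. Cutoff functions alone do not localize \eqref{MR}, because $a(x,Du)$ need not belong to $L^q$. We instead use a large penalty to force a global solution to follow $u$ in $Q_1$. Theorem \ref{thm:lip} is proved by a De Giorgi iteration in which the evolution in $\sigma$ replaces the Sobolev inequality.

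Section \ref{sec2} contains the preliminary inequalities. Theorems \ref{thm:glob}--\ref{thm:abs} are proved in Section \ref{sec3}, Theorem \ref{thm:int} and Corollary \ref{cor} in Section \ref{sec4}, and Theorem \ref{thm:lip} in Section \ref{sec5}.

\section{Notation and preliminary inequalities}\label{sec2}

\subsection{Notation}
Constants $c$ depend only on $p$, $q$, $L/\nu$, and $\kappa$. Constants $C$ may depend on the other data of the theorem being proved. We write $\|\cdot\|_q$ for the $L^q$ norm over the whole domain under consideration, and
$$
\delta_\sigma g(t)=g(t+\sigma)-g(t),\qquad m_\sigma g(t)=\int_0^1g(t+\theta\sigma)\,d\theta,\qquad z_\sigma=\frac{\delta_\sigma u}{\sigma}.
$$
If $v=u_t\in L^q$, then $z_\sigma=m_\sigma v$ is a $C^1$ function of $\sigma>0$ with values in $L^q$, it tends to $v$ as $\sigma\to0$, and
\begin{equation}\label{dsigma}
\sigma\,\partial_\sigma z_\sigma(t)=\int_0^1\big(v(t+\sigma)-v(t+\theta\sigma)\big)\,d\theta .
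\end{equation}

By the theory of monotone operators \cite[Chapter 2]{Lions}, problem \eqref{CD} has a unique weak solution for $f\in L^2(\Omega_T)$, and $f\mapsto u$ is a contraction from $L^1(0,T;L^2)$ to $C([0,T];L^2)$. By Picard iteration, one may add a zeroth order term which is Lipschitz in $u$. Testing with functions of a solution is justified by Steklov averages as usual.

\subsection{Algebraic and energy inequalities}
Let $V(\xi)=(s^2+|\xi|^2)^{(p-2)/4}\xi$. Given $\xi\ne\xi'$, put $W=s+|\xi|+|\xi'|$, $\Delta a=a(x,\xi)-a(x,\xi')$, and $\Delta V=V(\xi)-V(\xi')$. The following bounds are standard, with constants depending only on $p$:
\begin{equation}\label{basic}
\begin{gathered}
c^{-1}|\Delta V|^2\le W^{p-2}|\xi-\xi'|^2\le c|\Delta V|^2,\\
\langle\Delta a,\xi-\xi'\rangle\ge c^{-1}\nu|\Delta V|^2,\qquad |\Delta a|\le cLW^{p-2}|\xi-\xi'| .
\end{gathered}
\end{equation}
Since $|\xi-\xi'|\le W\le2(s+|\xi|)+|\xi-\xi'|$, they imply
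\begin{equation}\label{flux}
|\Delta a|\le cL\big(|\Delta V|^{2/p'}+1_{\{p>2\}}(s+|\xi|)^{(p-2)/2}|\Delta V|\big).
\end{equation}

For $\sigma>0$ and $\theta\in(0,1)$, let $\xi_0,\xi_1,\xi_2$ be the values of $Du(x,\cdot)$ at the times $t$, $t+\theta\sigma$, $t+\sigma$. We set $a_i=a(x,\xi_i)$ and $V_i=V(\xi_i)$.

\begin{lemma}\label{lem:three}
Let $b:\R^N\to[0,\infty)$ have convex sublevel sets, and let
$$e_\sigma=\sigma^{-2}\,b(z_\sigma)\,|\delta_\sigma V(Du)|^2 .$$
Then, pointwise and with $c=c(p)$,
\begin{multline*}
\sigma^{-2}b(z_\sigma(t))\big(L^{-1}|\xi_2-\xi_0|\,|a_2-a_1|+|V_2-V_1|^2\big)\\
\le c\big(e_\sigma(t)+\theta^2e_{\theta\sigma}(t)+(1-\theta)^2e_{(1-\theta)\sigma}(t+\theta\sigma)\big).
\end{multline*}
\end{lemma}
\begin{proof}
Let $\Lambda=s+\max|\xi_i|$, $d_\xi=\max|\xi_i-\xi_j|$, and $d_V=\max|V_i-V_j|$. We may assume $d_\xi>0$. A pair realizing $d_\xi$ satisfies $\Lambda/2\le s+|\xi_i|+|\xi_j|\le2\Lambda$, so $\Lambda^{p-2}d_\xi^2\le cd_V^2$. We also have $|a_2-a_1|\le cL\Lambda^{p-2}d_\xi$. Indeed, if $d_\xi\le\Lambda/2$, then $s+|\xi_i|\ge\Lambda/2$ for every $i$ and \eqref{basic} applies; otherwise we use $|a_i|\le L\Lambda^{p-1}$. Hence
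$$
L^{-1}|\xi_2-\xi_0||a_2-a_1|+|V_2-V_1|^2\le cd_V^2\le c|V_2-V_0|^2+c\min\{|V_1-V_0|,|V_2-V_1|\}^2 .
$$
Finally,
$$z_\sigma(t)=\theta z_{\theta\sigma}(t)+(1-\theta)z_{(1-\theta)\sigma}(t+\theta\sigma),$$
so $b(z_\sigma(t))$ is at most the larger of $b(z_{\theta\sigma}(t))$ and $b(z_{(1-\theta)\sigma}(t+\theta\sigma))$. The lemma follows.
\end{proof}

We approximate $\beta(z)=|z|^{q-2}z$ by
$$
\beta_k(z)=b_k(|z|)\,z,\qquad b_k(r)=(r^{2-q}+k^{-1})^{-1}\uparrow r^{q-2}.
$$
The map $\beta_k$ is $C^1$ and Lipschitz. Its derivative is $b_k(|z|)(I+\tau\Pi)$, where $\Pi$ is the orthogonal projection onto $\R z$ and $\tau$ lies between $0$ and $q-2$. For admissible $q$, we claim that
\begin{equation}\label{qell}
\langle\Delta a,D\beta_k(z)(\xi-\xi')\rangle\ge c^{-1}\nu\,b_k(|z|)\,|\Delta V|^2 .
\end{equation}
For $N=1$ this follows from \eqref{basic}. Let $N\ge2$ and $X=\xi-\xi'$. Integrating \eqref{angle} along a segment gives $\langle\Delta a,X\rangle\ge\kappa|\Delta a||X|$. Since $2\Pi-I$ is an isometry and $0\le\frac{\tau}{2+\tau}\le1-\frac2q$,
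$$
\langle\Delta a,(I+\tau\Pi)X\rangle=\frac{2+\tau}2\Big\langle\Delta a,X+\frac{\tau}{2+\tau}(2\Pi-I)X\Big\rangle\ge\Big(\kappa-1+\frac2q\Big)|\Delta a||X| .
$$
Together with \eqref{basic}, this proves \eqref{qell}. This inequality is a nonlinear form of the $L^q$-dissipativity conditions in \cite{CiM,CD}.

\begin{lemma}\label{lem:energy}
Let $q$ be admissible and let $P\ge0$ be bounded and measurable. For $i=1,2$, let $u_i$ solve
$$\partial_tu_i-\dv a(x,Du_i)+Pu_i=f_i\in L^2(\Omega_T)\cap L^q(\Omega_T)$$
with zero initial and lateral values. Then $\phi=u_1-u_2\in L^\infty(0,T;L^q)$ and
$$
\iint_{\{\phi\ne0\}}\big(P|\phi|^q+c^{-1}\nu|\phi|^{q-2}|V(Du_1)-V(Du_2)|^2\big)\le\iint(f_1-f_2)\cdot\beta(\phi).
$$
In particular, $P\|\phi\|_q\le\|f_1-f_2\|_q$ if $P$ is constant.
\end{lemma}
\begin{proof}
Let $B_k(z)=\int_0^{|z|}b_k(r)r\,dr$. Test the difference of the equations with $\beta_k(\phi)=DB_k(\phi)$ and use \eqref{qell}. If $q>2$, then $|\beta_k(z)|^{q'}\le|\beta_k(z)||z|\le qB_k(z)$, and therefore
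$$
\int B_k(\phi(t))\,dx\le\|f_1-f_2\|_q^q+q\int_0^t\!\!\int B_k(\phi).
$$
Gronwall's lemma and $k\to\infty$ give $\phi\in L^\infty(0,T;L^q)$. For $q\le2$ this is already known. We now pass to the limit in the tested equation, by monotone convergence on the left and dominated convergence on the right.
\end{proof}

\subsection{A one-dimensional estimate}
The terms containing $f$ are handled by an inequality related to Calder\'on's commutators; compare \cite{CDM}.

\begin{lemma}\label{lem:1d}
Let $H$ be a real Hilbert space, $2\le q<\infty$, and $0<\theta\le1$. For $f,v\in L^q(\R;H)$,
$$
\int_0^\infty\Big|\int_\R\delta_{\theta\sigma}f\cdot\beta(m_\sigma v)\,dt\Big|\,\frac{d\sigma}\sigma\le c(q)\,\|f\|_q\|v\|_q^{q-1}.
$$
\end{lemma}
\begin{proof}
By density and Fatou's lemma, we may assume that $\hat f$ and $\hat v$ are smooth and compactly supported in $\R\setminus\{0\}$. Let $\mathcal H$ be the Hilbert transform, normalized by $\partial_t=|\partial_t|\mathcal H$. We first show that
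\begin{equation}\label{square}
\|Sv\|_q\le c\|v\|_q,\qquad Sv(t):=\Big(\int_0^\infty\!\!\int_\R|\delta_\rho m_\sigma v(t)|^2\,\frac{d\rho\,d\sigma}{\rho^2}\Big)^{1/2}.
\end{equation}
Stein's theorem \cite{Stein}, in dimension one and for order $1/2$, gives after scaling
$$
\Big\|\Big(\int_\R|\delta_\rho\psi|^2\,\frac{d\rho}{\rho^2}\Big)^{1/2}\Big\|_q\le c(q)\big\||\partial_t|^{1/2}\psi\big\|_q,\qquad1<q<\infty .
$$
Thus $\mathcal T\psi=(\rho^{-1}\delta_\rho|\partial_t|^{-1/2}\psi)_{\rho\in\R}$ is a bounded linear map from $L^q(\R)$ to $L^q(\R;L^2(d\rho))$. By the Marcinkiewicz--Zygmund randomization argument, it remains bounded on functions with values in any Hilbert space. We may therefore apply it twice. Since $\mathcal T\mathcal T\mathcal Hv=(-\rho^{-1}\delta_\rho m_\sigma v)_{\rho,\sigma}$, we obtain \eqref{square}.

Put $g=\mathcal Hf$, so that $\sigma^{-1}\delta_{\theta\sigma}f=\theta|\partial_t|m_{\theta\sigma}g$. By Plancherel's theorem,
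$$
\frac1\sigma\int_\R\delta_{\theta\sigma}f\cdot\beta(m_\sigma v)\,dt=\frac\theta{2\pi}\iint_{\R^2}\delta_\rho m_{\theta\sigma}g\cdot\delta_\rho[\beta(m_\sigma v)]\,\frac{d\rho\,dt}{\rho^2}.
$$
We use $|\beta(y)-\beta(y')|\le(q-1)(|y|^{q-2}+|y'|^{q-2})|y-y'|$. The two resulting integrals are equal, by the substitution $(t,\rho)\mapsto(t+\rho,-\rho)$. Let $v^*=\sup_{\sigma>0}m_\sigma|v|$. By the Cauchy--Schwarz inequality in $(\rho,\sigma)$, the left-hand side of the lemma is at most
$$c\sqrt\theta\int_\R(v^*)^{q-2}\,Sg\,Sv\,dt .$$
H\"older's inequality, the maximal theorem, and \eqref{square} finish the proof.
\end{proof}

\section{Global estimates}\label{sec3}

\subsection{The case $q\ge2$}

\begin{proof}[Proof of Theorem \ref{thm:glob} for $q\ge2$]
\emph{Step 1: Reduction to the whole time axis.}
By \eqref{eq:u}, it suffices to estimate $u_t$. Let $f\in C_c^\infty(\Omega_T)$ and $\epsilon>0$, and let $u$ solve
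$$u_t-\dv a(x,Du)+\epsilon u=f\quad\text{in }\Omega\times(0,\infty)$$
with zero initial and lateral values. Extended by zero, $u$ is a solution in $\Omega\times\R$. We apply Lemma \ref{lem:energy} to the pairs $(u,0)$ and $(u(\cdot,\cdot+\sigma),u)$, starting from a negative time and letting the final time tend to infinity. This gives
$$\epsilon\|u\|_q\le\|f\|_q,\qquad \epsilon\|\delta_\sigma u\|_q\le\sigma\|f_t\|_q .$$
Hence $v=u_t\in L^q(\Omega\times\R)$, and $F=f-\epsilon u$ satisfies $\|F\|_q\le2\|f\|_q$. We shall prove
\begin{equation}\label{goal}
\|v\|_q^q\le c\|F\|_q\|v\|_q^{q-1}.
\end{equation}
The theorem then follows by letting $\epsilon\to0$ and approximating a general $f$ in $L^q$, since in both limits the solutions converge in $C([0,T];L^2)$.

\emph{Step 2: The evolution in time.}
Take $b(z)=|z|^{q-2}$ in Lemma \ref{lem:three}, with $b\equiv1$ if $q=2$, and put $E(\sigma)=\iint e_\sigma\,dxdt$. Note that $\delta_\sigma Du=0$ a.e.\ on $\{\delta_\sigma u=0\}$. Lemma \ref{lem:energy} for the second pair above, divided by $\sigma^q$, gives
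$$
\nu E(\sigma)\le\frac c\sigma\iint\delta_\sigma F\cdot\beta(m_\sigma v)\,dxdt .
$$
We integrate in $\sigma$, apply Lemma \ref{lem:1d} for a.e.\ $x$, and use H\"older's inequality in $x$. The result is
\begin{equation}\label{diss}
\nu\int_0^\infty E(\sigma)\,d\sigma\le c\|F\|_q\|v\|_q^{q-1}.
\end{equation}

\emph{Step 3: The evolution in the step.}
Let $h(\sigma)=\frac1q\|z_\sigma\|_q^q$. Then $h(0+)=\frac1q\|v\|_q^q$, and $h(\infty)=0$ because $u\in L^q$. By \eqref{dsigma} and $v=F+\dv a(x,Du)$,
\begin{equation}\label{hprime}
-h'(\sigma)=-\frac1\sigma\int_0^1\!\!\iint\beta(z_\sigma)\cdot\big(\delta_\sigma F-\delta_{\theta\sigma}F+\dv(a_2-a_1)\big)\,dxdt\,d\theta .
\end{equation}
For a.e.\ $(t,\theta)$ we have $\dv(a_2-a_1)\in L^q(\Omega)$ and $\beta_k(z_\sigma)\in W_0^{1,p}(\Omega)\cap L^2(\Omega)$. Integrating by parts with $\beta_k$ in place of $\beta$ and letting $k\to\infty$, we find
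$$
-\frac1\sigma\int_\Omega\beta(z_\sigma)\cdot\dv(a_2-a_1)\,dx\le\frac{q-1}{\sigma^2}\int_\Omega|z_\sigma|^{q-2}|\xi_2-\xi_0|\,|a_2-a_1|\,dx .
$$
By Lemma \ref{lem:three}, the divergence term therefore contributes at most
$$
cL\Big(E(\sigma)+\int_0^1\theta^2E(\theta\sigma)\,d\theta\Big)
$$
to \eqref{hprime}. The integral of this expression over $\sigma>0$ is $\frac32cL\int_0^\infty E$, which is controlled by \eqref{diss}. The integral of the terms containing $F$ is controlled by Lemma \ref{lem:1d}. Thus integration of \eqref{hprime} over $(0,\infty)$ gives \eqref{goal}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:abs}]
Let $f\in C_c^\infty((0,T);H)$. By \cite[Chapter III]{Brezis}, the problem $u'+Au+\epsilon u\ni f$, $u(0)=0$, has a locally Lipschitz strong solution on $(0,\infty)$. Extend it by zero, and put $F=f-\epsilon u$ and $u^*=F-u'\in Au$. We repeat the preceding proof with $q=2$ and
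$$E(\sigma)=\sigma^{-2}\int_\R\langle\delta_\sigma u^*,\delta_\sigma u\rangle\,dt\ge0 .$$
Steps 1 and 2 use only monotonicity. They give $u,u'\in L^2(\R;H)$, $\|F\|_2\le2\|f\|_2$, and $\int_0^\infty E\le c\|F\|_2\|u'\|_2$.

In \eqref{hprime}, the divergence term is replaced by the integral of $\sigma^{-2}\langle u_2^*-u_1^*,u_2-u_0\rangle$, where the subscripts refer to the same three times. By \eqref{ab},
$$
\langle u_2^*-u_1^*,u_2-u_0\rangle\le\langle u_2^*-u_1^*,u_2-u_1\rangle+\gamma\langle u_2^*-u_0^*,u_2-u_0\rangle .
$$
This term thus contributes at most $\gamma E(\sigma)+\int_0^1\theta^2E(\theta\sigma)\,d\theta$, and we get $\|u'\|_2\le c(1+\gamma)\|f\|_2$.

Now let $\epsilon\to0$ and approximate a general $f$. The solutions converge uniformly on $[0,T]$, and their derivatives converge weakly in $L^2(0,T;H)$. The limit is a strong solution, since the graph of $A$ in $L^2(0,T;H)$ is strongly-weakly closed.
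\end{proof}

\subsection{The case $1<q<2$ and measure data}
In this subsection $N=1$.

\begin{lemma}\label{lem:lusin}
Let $u$ solve \eqref{CD} with $f\in L^2(\Omega_T)$. For each $\lambda>0$ there is $y\in L^p(0,T;W_0^{1,p})$, with norm bounded independently of $f$, such that
$$
\lambda^2|\{u\ne y\}|+\|y_t\|_2^2\le c\iint\min\{f^2,\lambda|f|\}.
$$
\end{lemma}
\begin{proof}
Let $y_\epsilon$ solve \eqref{CD} with the right-hand side $g_\epsilon=\lambda\tanh((u-y_\epsilon)/\epsilon)$. Since $g_\epsilon$ is an increasing function of $u-y_\epsilon$, testing the difference of the equations with it gives $\iint(f-g_\epsilon)g_\epsilon\ge0$. Hence
\begin{equation}\label{geps}
\iint g_\epsilon^2\le\iint(2fg_\epsilon-g_\epsilon^2)\le\iint\min\{f^2,2\lambda|f|\}.
\end{equation}
By the case $q=2$ of Theorem \ref{thm:glob}, $\|\partial_ty_\epsilon\|_2\le c\|g_\epsilon\|_2$. Since $|g_\epsilon|\le\lambda$, the energy estimate bounds $y_\epsilon$ in $L^p(0,T;W_0^{1,p})$ independently of $\epsilon$ and $f$. By Rellich's theorem, $y_\epsilon\to y$ a.e.\ along a sequence $\epsilon\to0$. On $\{u\ne y\}$ we have $|g_\epsilon|\to\lambda$ a.e. The lemma follows from \eqref{geps}, Fatou's lemma, and weak lower semicontinuity.
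\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:glob} for $1<q<2$]
Both $u$ and $y$ are Sobolev functions, so $u_t=y_t$ a.e.\ on $\{u=y\}$. Therefore
$$
|\{|u_t|>\lambda\}|\le|\{u\ne y\}|+\lambda^{-2}\|y_t\|_2^2\le c\lambda^{-2}\iint\min\{f^2,\lambda|f|\}.
$$
Multiplying by $q\lambda^{q-1}$ and integrating in $\lambda$ gives $\|u_t\|_q^q\le c\big(\frac1{q-1}+\frac1{2-q}\big)\|f\|_q^q$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:meas}]
Fix $\lambda>0$, and let $y_k$ be given by Lemma \ref{lem:lusin} for the approximating solutions $u_k$. Along a subsequence, $y_k\to y$ a.e.\ and $\partial_ty_k\rightharpoonup y_t$ in $L^2$. Almost every point of $\{u\ne y\}$ lies in $\{u_k\ne y_k\}$ for all large $k$. Hence
$$
\lambda^2|\{u\ne y\}|+\|y_t\|_2^2\le c\lambda|\mu|(\Omega_T).
$$
For a.e.\ $x$, the function $y(x,\cdot)$ is absolutely continuous. By the Lebesgue density theorem in $t$, the derivative $\partial_t^{\rm ap}u$ exists and equals $y_t$ a.e.\ on $\{u=y\}$. As $\lambda$ is arbitrary, it exists a.e. The estimate follows from Chebyshev's inequality as above.
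\end{proof}

\begin{remark}\label{rem:sharp}
Identify $\R^2$ with $\mathbb C$ and let $a(\xi)=e^{i\vartheta}\xi$ with $0<\vartheta<\pi/2$. Then $p=2$ and $\kappa=\cos\vartheta$. A solution in one space dimension is
$$\Gamma(x,t)=w^{-1/2}e^{-x^2/(4w)},\qquad w=e^{-i(\pi-\vartheta)/2}+e^{i\vartheta}t .$$
Put $\Phi(t)=\|\Gamma(\cdot,t)\|_{L^q(\R)}$. Then $\Phi^q$ is a constant multiple of $|w|^{1-q/2}(\operatorname{Re}w)^{-1/2}$, so $\Phi'(0)$ has the sign of $1-\frac2q-\kappa$. If this number is positive, $\Phi$ is strictly increasing on some interval $[0,T]$.

Let $u=\chi(t)\prod_{j=1}^n\Gamma(x_j,t)$, where $\chi$ is smooth, $\chi(0)=0$, and $\chi=1$ on $[T/2,T]$. Then $\|f\|_q\le C\Phi(T/2)^n$ and $\|u_t\|_q\ge T^{-1/q'}\Phi(T)^n$, with $C$ independent of $n$. Cutting $u$ off on a large ball, we see that \eqref{MR} cannot hold uniformly in $n$.
\end{remark}

\section{Interior estimates}\label{sec4}

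\subsection{The cutoff term}
The next lemma concerns a single time slice. When $p>2$, the weight $|Du|^{p-2}$ in the cutoff term may be unbounded, and we control it by using the equation once more.

Let $B$ be a ball and let $y,\phi\in W^{1,p}(B;\R^N)$. Let $b\ge0$ be bounded and measurable, let $0\le\varphi\le|\phi|$ be measurable, and let $\chi\ge0$ be Lipschitz with compact support in $B$. We form $W$, $\Delta a$, $\Delta V$ from $\xi=Dy+D\phi$ and $\xi'=Dy$, and set
$$
G=\int_B\chi^p\,b\,|\Delta V|^2,\qquad Z=\int_B\chi^{p-1}|D\chi|\,|\Delta a|\,b\varphi .
$$

\begin{lemma}\label{lem:cut}
Let $\epsilon\in(0,1)$.
\begin{itemize}
\item[(i)] If $p\le2$, then $Z\le\epsilon G+C_\epsilon\int_B|D\chi|^p\,b\varphi^p$.
\item[(ii)] Let $p>2$, $|y|,|\phi|\le2M$, and $F:=\dv a(x,Dy)\in L^1(B)$. Suppose that $\Psi=b\varphi^2$ belongs to $W^{1,p}(B)$ and $|D\Psi|\le C_0b\varphi|D\phi|$. Put
$$I=\int_B(\chi^p+|D\chi|^p)\Psi,\qquad J=\int_B\chi^p|F|\Psi,\qquad U=\int_B\chi^pW^p\Psi .$$
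Then $U\le C(G+I+J)$ and $Z\le\epsilon(G+J)+C_\epsilon I$.
\end{itemize}
Apart from $\epsilon$, the constants depend only on $p$, $\nu$, $L$, $s$, $M$, and $C_0$.
\end{lemma}
\begin{proof}
Part (i) follows from \eqref{flux} and Young's inequality.

For (ii), we test $\dv a(x,Dy)=F$ with $\chi^p\Psi y$ and use H\"older's inequality and \eqref{basic}:
\begin{align*}
\int_B\chi^p\Psi\langle a(x,Dy),Dy\rangle&\le CJ+C\int_BW^{p-1}\big(\chi^{p-1}|D\chi|\Psi+\chi^p\,b\varphi|D\phi|\big)\\
&\le C\big(J+U^{1/p'}I^{1/p}+U^{1/2}G^{1/2}\big).
\end{align*}
Since $W^p\le C(1+\langle a(x,Dy),Dy\rangle+|\Delta V|^2)$ and $\Psi\le4M^2b$, it follows that
$$U\le C\big(G+I+J+U^{1/p'}I^{1/p}+U^{1/2}G^{1/2}\big).$$
As $U$ is finite, Young's inequality gives the first bound. Next, $|\Delta a|\le CW^{(p-2)/2}|\Delta V|$, so H\"older's inequality yields
$$
Z\le CG^{\frac12}U^{\frac{p-2}{2p}}I^{\frac1p}\le C(G+I+J)^{1/p'}I^{1/p}.
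$$
The second bound follows from Young's inequality.
\end{proof}

\subsection{Proofs of Theorem \ref{thm:int} and Corollary \ref{cor}}

\begin{proof}[Proof of Theorem \ref{thm:int}]
\emph{Step 1: Choice of the penalty.}
Let $d$ be the Euclidean distance to $Q_1$ in $\R^{n+1}$. For $j\ge1$, put
$$
P=(d+j^{-1})^{-\gamma},\qquad\gamma=2\max\{p,p'\},\qquad\ell=q-1+\frac p\gamma .
$$
Then $0<\ell<q$ and $\ell\le q-2+p$. Let $0\le\zeta\le1$ be smooth, equal to $1$ on $Q_{3/2}$, and zero near the parabolic boundary of $Q_2$. Set $\chi=\zeta P^{(q-1)/p}$.

In $Q_2$ we have $P\ge C^{-1}$ and $|DP|+|P_t|\le CP^{1+1/\gamma}$. Outside $Q_{3/2}$ we have $P\le C$. Hence, with constants independent of $j$,
\begin{equation}\label{weights}
\chi^p\le P^{q-1},\qquad P^q\le\chi^pP+C,\qquad\chi^p+|D\chi|^p+|\partial_t(\chi^p)|\le CP^\ell .
\end{equation}

\emph{Step 2: A global solution which follows $u$.}
Let $K\ge1$ be a constant to be chosen, and let $y$ solve
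$$
y_t-\dv a(x,Dy)+Ky=P(u-y)\quad\text{in }Q_2
$$
with zero initial and lateral values. Write $\phi=u-y$ and $g=P\phi$. By Lemma \ref{lem:energy}, first with the coefficient $K+P$ and then with $K$, we have $y,g\in L^2\cap L^q$ and $K\|y\|_q\le\|g\|_q$. Theorem \ref{thm:glob} therefore gives
\begin{equation}\label{yest}
\|y_t\|_q+\|\dv a(x,Dy)\|_q\le c\|g\|_q .
\end{equation}
In case (ii), testing with $(y\cdot e-M)_+e$ for unit vectors $e\in\R^N$ shows that $|y|\le M$. This is the only place where we use that $a(x,\xi)$ is a multiple of $\xi$.

\emph{Step 3: A uniform bound for $g$.}
With $\Delta a=a(x,Du)-a(x,Dy)$, the difference satisfies
$$
\phi_t-\dv(\Delta a)+(P+K)\phi=f+Ku .
$$
We test with $\chi^p\beta_k(\phi)$ and use the notation of Lemma \ref{lem:cut} with $b=b_k(|\phi|)$ and $\varphi=|\phi|$. By \eqref{qell} and \eqref{weights},
$$
\iint\chi^pP\,b|\phi|^2+\frac\nu c\int G\,dt\le\|f+Ku\|_q\|g\|_q^{q-1}+C\iint P^\ell|\phi|^q+p\int Z\,dt .
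$$
We apply Lemma \ref{lem:cut} on a.e.\ slice and absorb the term containing $G$. In case (i), the remaining error is at most $C\iint P^\ell|\phi|^{q-2+p}$. In case (ii), it is at most
$$p\epsilon\int J\,dt+C_\epsilon\iint P^\ell|\phi|^q .$$
By \eqref{weights} and \eqref{yest},
$$
\int J\,dt\le2M\|\dv a(x,Dy)\|_q\|g\|_q^{q-1}\le C\|g\|_q^q,
$$
so we can fix $\epsilon$ with $p\epsilon\int J\,dt\le\frac18\|g\|_q^q$. For $\ell\le r\le q$, Young's inequality gives
$$
CP^\ell|\phi|^r=C|g|^\ell|\phi|^{r-\ell}\le\tfrac18|g|^q+C'(1+|\phi|^q).
$$
Letting $k\to\infty$ and using the second inequality in \eqref{weights}, we obtain in both cases
$$
\|g\|_q^q\le\|f+Ku\|_q\|g\|_q^{q-1}+\tfrac14\|g\|_q^q+C_1(1+\|\phi\|_q^q),
$$
where $C_1$ is independent of $j$ and $K$. Now $\|\phi\|_q\le\|u\|_q+K^{-1}\|g\|_q$. Choosing $K$ with $2^qC_1K^{-q}\le\frac14$, we arrive at
\begin{equation}\label{gest}
\|g\|_q\le4\|f\|_q+C .
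\end{equation}

\emph{Step 4: Conclusion.}
On $Q_1$ we have $u-y=j^{-\gamma}g$. By \eqref{gest}, $y\to u$ in $L^q(Q_1)$ as $j\to\infty$. The theorem follows from \eqref{yest}, \eqref{gest}, and weak lower semicontinuity.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
By Theorem \ref{thm:int}, scaling, and covering, $\mu:=f-u_t\in L^q_{\rm loc}(\Omega_T)$. For a.e.\ $t$, the slice $u(\cdot,t)\in W^{1,p}$ solves $-\dv a(x,Du)=\mu(\cdot,t)$. Fix a ball $B$ with $8B\Subset\Omega$. The function $\Theta(t)=1+\|\mu(\cdot,t)\|_{L^q(8B)}$ belongs to $L^q_{\rm loc}(0,T)$. Since $u$ is bounded, the elliptic Caccioppoli inequality gives
$$\big\||Du(\cdot,t)|+s\big\|_{L^p(4B)}^{p-1}\le C\,\Theta(t)^{1/p'}\le C\,\Theta(t).$$

For (i), we use \cite[Theorem 1]{DKM}. It states that, for $1<q<2+\sigma_0$,
$$
\|D[a(Du)]\|_{L^q(B)}\le C\big\||a(Du)|+s^{p-1}\big\|_{L^1(2B)}+C\|\mu\|_{L^q(2B)}
$$
for elliptic SOLA. Our slices are SOLA in $4B$. Indeed, the mollifications of $\mu(\cdot,t)$ converge in $L^1\cap W^{-1,p'}$, so the corresponding solutions with boundary value $u(\cdot,t)$ converge in $W^{1,p}$.

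For (ii), the estimates of \cite{DM,DZ1}, recalled in \cite[Section 1.1]{DZ2}, give
$$
\|Du\|_{L^\infty(B)}^{p-1}\le C\sup_{x}\int_{8B}\frac{|\mu(x',t)|}{|x-x'|^{n-1}}\,dx'+C\big\||Du|+s\big\|_{L^p(4B)}^{p-1}.
$$
In both cases the right-hand side is at most $C\,\Theta(t)$; in the second we use $q>n$. It remains to integrate the $q$-th power in $t$.
\end{proof}

\section{Lipschitz continuity in time}\label{sec5}

\begin{proof}[Proof of Theorem \ref{thm:lip}]
\emph{Step 1: Cylinders and levels.}
Let $K_R=B_R\times(-R,R)$. After a translation and a dilation, we may assume $K_4\Subset\Omega_T$. By Theorem \ref{thm:int}, $v=u_t$ belongs to $L^q(K_3)$ for every finite $q$. By \cite[Chapters III and IV]{DiB}, or the De Giorgi--Nash theorem if $p=2$, we have $u\in C^{0,\alpha_0}(K_3)$ for some $\alpha_0\in(0,1)$, with respect to the Euclidean metric. The exponent and all these norms are controlled by the data. Put
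$$
\vartheta=\min\{\alpha,p-1\},\qquad\gamma=\frac{\alpha_0}{n+1},\qquad\epsilon_0=\frac{\gamma\vartheta}2 .
$$
For $\Lambda\ge1$ and $j\ge0$, define
$$
R_j=1+2^{-j},\qquad\lambda_j=\Lambda(2-2^{-j}),\qquad Y_j=\iint_{K_{R_j}}(v-\lambda_j)_+^2 .
$$
We shall prove that
\begin{equation}\label{DG}
Y_{j+1}\le C^{j+1}Y_j^{1+\epsilon_0}
\end{equation}
with $C$ independent of $j$ and $\Lambda$.

Fix $j$ with $Y_j>0$, and abbreviate $R=R_{j+1}$, $\lambda=\lambda_{j+1}$, and $d=2^{-j-3}$. Then $R_j=R+4d$ and $\lambda-\lambda_j\ge4d$. We write $A\lesssim A'$ for $A\le Cd^{-C}A'$. Let $0<\sigma\le d$ and $\psi_\sigma=(z_\sigma-\lambda)_+$. By Jensen's inequality,
\begin{equation}\label{jensen}
\iint_{K_{R+3d}}(z_\sigma-\lambda_j)_+^2\le Y_j .
\end{equation}
Hence $|K_{R+3d}\cap\{\psi_\sigma>0\}|\le d^{-2}Y_j$. Since $\psi_\sigma\le m_\sigma|v|$ and $v$ lies in every $L^q(K_3)$, H\"older's inequality gives
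\begin{equation}\label{X}
\iint_{K_{R+3d}}(1+|v|)(\psi_\sigma+\psi_\sigma^2+\psi_\sigma^p)\lesssim X:=Y_j^{1-\epsilon_0}.
\end{equation}

\emph{Step 2: The evolution in time.}
Take $b=1_{(\lambda,\infty)}$ in Lemma \ref{lem:three}, and put
$$E(\sigma)=\iint_{K_{R+2d}}e_\sigma,\qquad W=s+|\xi_0|+|\xi_2| .$$
Let $\chi$ be a standard cutoff function supported in $K_{R+3d}$ and equal to $1$ on $K_{R+2d}$. The function $\phi=\delta_\sigma u$ solves $\phi_t-\dv(a_2-a_0)=\delta_\sigma f$. We test with $\chi^p\varphi$, where $\varphi=(\phi-\lambda\sigma)_+=\sigma\psi_\sigma$. In the notation of Lemma \ref{lem:cut}, with $y=u(\cdot,t)$ and the weight $1_{\{\varphi>0\}}$, this gives
$$
\int G\,dt\le C\iint\big(|\partial_t(\chi^p)|\varphi^2+\sigma^\alpha\chi^p\varphi\big)+C\int Z\,dt .
$$
We apply that lemma with $F=v-f$, absorb the term containing $G$, and divide by $\sigma^2$. For $p>2$ we also use its bound for $U$. By \eqref{X}, we obtain
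\begin{equation}\label{Eloc}
\begin{aligned}
&E(\sigma)+1_{\{p>2\}}\iint_{K_{R+2d}}W^p\psi_\sigma^2\\
&\quad\lesssim\iint_{K_{R+3d}}\big((1+|v|)\psi_\sigma^2+\sigma^{\alpha-1}\psi_\sigma+\sigma^{p-2}\psi_\sigma^p\big)\lesssim\sigma^{\vartheta-1}X .
\end{aligned}
\end{equation}

\emph{Step 3: The evolution in the step.}
Let $\eta$ be a standard cutoff function supported in $K_{R+d}$ and equal to $1$ on $K_R$. Set $h(\sigma)=\frac12\iint\eta\psi_\sigma^2$, so that $Y_{j+1}\le2h(0+)$. By \eqref{dsigma} and the equation,
$$
-h'(\sigma)=\frac1\sigma\int_0^1\!\!\iint\Big(\langle a_2-a_1,D(\eta\psi_\sigma)\rangle-\eta\psi_\sigma\big(f(t+\sigma)-f(t+\theta\sigma)\big)\Big)\,dxdt\,d\theta .
$$
The term containing $f$ is $\lesssim\sigma^{\alpha-1}X$. For the other term, we have $D\psi_\sigma=\sigma^{-1}b(z_\sigma)(\xi_2-\xi_0)$. By \eqref{flux} with $\xi=\xi_2$ and Young's inequality,
$$
\frac1\sigma|a_2-a_1|\psi_\sigma\le C\Big(\sigma^{-2}b(z_\sigma)|V_2-V_1|^2+\sigma^{p-2}\psi_\sigma^p+1_{\{p>2\}}(1+W^p)\psi_\sigma^2\Big).
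$$
We now use Lemma \ref{lem:three}, \eqref{X}, and \eqref{Eloc}. Time shifts of $K_{R+d}$ by at most $d$ stay in $K_{R+2d}$, so
$$
-h'(\sigma)\lesssim\sigma^{\vartheta-1}X+E(\sigma)+\int_0^1\theta^2E(\theta\sigma)\,d\theta\lesssim\sigma^{\vartheta-1}X .
$$
Since $\vartheta>0$, we may integrate from $0$ to get
\begin{equation}\label{Ystep}
Y_{j+1}\le2h(\sigma)+Cd^{-C}\sigma^\vartheta Y_j^{1-\epsilon_0},\qquad0<\sigma\le d .
\end{equation}

\emph{Step 4: Choice of the step and conclusion.}
Suppose that $h(\sigma)>0$. Then $z_\sigma>\lambda$ at some point of $K_{R+d}$. The $C^{0,\alpha_0}$ seminorm of $z_\sigma$ is at most $C/\sigma$. Hence $z_\sigma>\lambda_j+d$ on the ball in $\R^{n+1}$ of radius $(d\sigma/C)^{1/\alpha_0}\le d$ about that point. By \eqref{jensen},
$$Y_j\ge C^{-1}d^2(d\sigma)^{1/\gamma}.$$
This is impossible for $\sigma=\sigma_j:=C_2d^{-3}Y_j^\gamma$ if $C_2$ is large.

Thus, if $\sigma_j\le d$, then $h(\sigma_j)=0$, and \eqref{Ystep} gives $Y_{j+1}\lesssim Y_j^{1-\epsilon_0+\gamma\vartheta}=Y_j^{1+\epsilon_0}$. If $\sigma_j>d$, then $1\lesssim Y_j^{\epsilon_0}$, and so $Y_{j+1}\le Y_j\lesssim Y_j^{1+\epsilon_0}$. This proves \eqref{DG}.

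Finally, $Y_0\le\Lambda^{-1}\|v\|_{L^3(K_2)}^3$. If $\Lambda$ is large in terms of the data, then \eqref{DG} implies $Y_j\to0$; see \cite[Chapter I, Lemma 4.1]{DiB}. Hence $v\le2\Lambda$ a.e.\ in $K_1$. The same argument, applied to $-u$ with the field $-a(x,-\xi)$, gives the lower bound. The bound for $\dv a(x,Du)$ follows from \eqref{eq:u}.
\end{proof}

\begin{remark}\label{rem:time}
Let $n=1$, $0<\alpha<1$, and $\psi_j=\sin(2^jx+4^jt)$. For small $\epsilon>0$, put
$$
u=x+\epsilon\sum_{j\ge1}2^{-j(1+\alpha)}\psi_j,\qquad\mathcal J=1+\epsilon\sum_{j\ge1}2^{-j\alpha}\psi_j .
$$
Then $u_t=\mathcal J_x=(\mathsf a\,u_x)_x$, where $\mathsf a(x,t)=\mathcal J/u_x$ is H\"older continuous and close to $1$. The periodic distribution $u_t$ has unbounded Fourier coefficients, so it is not locally integrable. Thus Theorems \ref{thm:lip} and \ref{thm:int} do not extend to all the time dependent coefficients allowed in \cite{KM,DZ2}.
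\end{remark}

\begin{thebibliography}{99}

\bibitem{ABDM} P. Andrade, V. B\"ogelein, F. Duzaar, and K. Moring. Calder\'on--Zygmund estimates for parabolic $p$-Laplacian systems with non-divergence form right-hand sides. arXiv:2604.21727, 2026.

\bibitem{AH} W. Arendt and D. Hauer. Maximal $L^2$-regularity in nonlinear gradient systems and perturbations of sublinear growth. arXiv:1903.05733, 2019.

\bibitem{AE} P. Auscher and M. Egert. On non-autonomous maximal regularity for elliptic operators in divergence form. \emph{Arch. Math.}, 107:271--284, 2016.

\bibitem{BH} J.-B. Baillon and G. Haddad. Quelques propri\'et\'es des op\'erateurs angle-born\'es et $n$-cycliquement monotones. \emph{Israel J. Math.}, 26:137--150, 1977.

\bibitem{BC} P. B\'enilan and M. G. Crandall. Regularizing effects of homogeneous evolution equations. In \emph{Contributions to analysis and geometry}, 23--39. Johns Hopkins Univ. Press, 1981.

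\bibitem{Brezis} H. Br\'ezis. \emph{Op\'erateurs maximaux monotones et semi-groupes de contractions dans les espaces de Hilbert}. North-Holland, 1973.

\bibitem{BB} H. Br\'ezis and F. E. Browder. Nonlinear integral equations and systems of Hammerstein type. \emph{Adv. Math.}, 18:115--147, 1975.

\bibitem{BS} H. Br\'ezis and W. A. Strauss. Semi-linear second-order elliptic equations in $L^1$. \emph{J. Math. Soc. Japan}, 25:565--590, 1973.

\bibitem{CD} A. Carbonaro and O. Dragi\v{c}evi\'c. Convexity of power functions and bilinear embedding for divergence-form operators with complex coefficients. \emph{J. Eur. Math. Soc.}, 22:3175--3221, 2020.

\bibitem{CiM} A. Cialdea and V. Maz'ya. Criterion for the $L^p$-dissipativity of second order differential operators with complex coefficients. \emph{J. Math. Pures Appl.}, 84:1067--1100, 2005.

\bibitem{CM} A. Cianchi and V. Maz'ya. Second-order regularity for parabolic $p$-Laplace problems. arXiv:1810.08153, 2018.

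\bibitem{CDM} R. R. Coifman, G. David, and Y. Meyer. La solution des conjectures de Calder\'on. \emph{Adv. Math.}, 48:144--148, 1983.

\bibitem{DKM} C. De Filippis, T. Kuusi, and G. Mingione. Nonlinear Calder\'on--Zygmund theorems. arXiv:2612.00590, 2026.

\bibitem{dS} L. de Simon. Un'applicazione della teoria degli integrali singolari allo studio delle equazioni differenziali lineari astratte del primo ordine. \emph{Rend. Sem. Mat. Univ. Padova}, 34:205--223, 1964.

\bibitem{DiB} E. DiBenedetto. \emph{Degenerate parabolic equations}. Springer, 1993.

\bibitem{DZ1} H. Dong and H. Zhu. Gradient estimates for singular $p$-Laplace type equations with measure data. arXiv:2102.08584, 2021.

\bibitem{DZ2} H. Dong and H. Zhu. Gradient estimates for singular parabolic $p$-Laplace type equations with measure data. arXiv:2111.03050, 2021.

\bibitem{DM} F. Duzaar and G. Mingione. Gradient estimates via linear and nonlinear potentials. \emph{J. Funct. Anal.}, 259:2961--2998, 2010.

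\bibitem{FS} J. Frehse and S. Schwarzacher. On regularity of the time derivative for degenerate parabolic systems. \emph{SIAM J. Math. Anal.}, 47:3917--3943, 2015.

\bibitem{HLZ1} X. Hao, Y. Li, and Z. Zhao. Local behavior of solutions to inhomogeneous singular parabolic $p$-Laplace equations. arXiv:2609.18815, 2026.

\bibitem{HLZ2} X. Hao, Y. Li, and Z. Zhao. Regularity for solutions to inhomogeneous degenerate parabolic $p$-Laplace equations. arXiv:2610.01724, 2026.

\bibitem{Kaplan} S. Kaplan. Abstract boundary value problems for linear parabolic equations. \emph{Ann. Scuola Norm. Sup. Pisa (3)}, 20:395--419, 1966.

\bibitem{KM} T. Kuusi and G. Mingione. Gradient regularity for nonlinear parabolic equations. \emph{Ann. Sc. Norm. Super. Pisa Cl. Sci. (5)}, 12:755--822, 2013.

\bibitem{Lamberton} D. Lamberton. \'Equations d'\'evolution lin\'eaires associ\'ees \`a des semi-groupes de contractions dans les espaces $L^p$. \emph{J. Funct. Anal.}, 72:252--262, 1987.

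\bibitem{LLYZ} S.-C. Lee, Y. Lian, H. Yun, and K. Zhang. Time derivative estimates for parabolic $p$-Laplace equations and applications to optimal regularity. Preprint, 2025.

\bibitem{LZ} Y. Li and Z. Zhao. Local regularity for solutions to singular and degenerate quasilinear parabolic equations. arXiv:2610.37538, 2026.

\bibitem{Lindqvist} P. Lindqvist. The time derivative in a singular parabolic equation. \emph{Differential Integral Equations}, 30:795--808, 2017.

\bibitem{Lions} J.-L. Lions. \emph{Quelques m\'ethodes de r\'esolution des probl\`emes aux limites non lin\'eaires}. Dunod, 1969.

\bibitem{OSS} Y. Ouyang, D. Spector, and C. B. Stockdale. A dimension-free weak-type $(1,1)$ bound for the vector Riesz transform on $\R^n$. arXiv:2608.18068, 2026.

\bibitem{Stein} E. M. Stein. The characterization of functions arising as potentials. \emph{Bull. Amer. Math. Soc.}, 67:102--104, 1961.

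\end{thebibliography}
\end{document}
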